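\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\oX}{\overline{X}}
\DeclareMathOperator{\ipart}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Matrix models with arbitrary weights:\\ universality from the one-point function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

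\begin{abstract}
We consider $\beta$-ensembles whose weight is an arbitrary measure,
which may depend on the matrix dimension in any way. For every
$\beta>0$ we prove that the local statistics converge to the $\Sine$
process if and only if the rescaled one-point function converges weakly
to the constant $1$. Thus the convergence of the first correlation
function forces that of all the others. In particular, convergence of
the mean density of states in total variation implies bulk universality
at most energies. For $\beta=2$ we also show that a normalized average
of a ratio of characteristic polynomials is a harmonic map into a
negatively curved disc, with boundary values given by the mean counting
function. This yields an explicit comparison between any two unitary
ensembles, with a constant independent of the weights and the
dimensions.
\end{abstract}

\hspace{.26cm} 2020 MSC: 60B20, 82B21, 42C05, 58E20.
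\tableofcontents

\section{Introduction}
\subsection{Background}

This article is concerned with the local statistics of the probability
measures
\begin{equation}
\label{eq:ens}
\frac{1}{Z}\prod_{1\le j<l\le N}|x_l-x_j|^\beta\prod_{j=1}^N\mu(dx_j),
\qquad x\in\R^N,
\end{equation}
where $\beta>0$ and the \emph{weight} $\mu$ is any Radon measure on $\R$
for which $0<Z<\infty$. We call $X=\sum_j\delta_{x_j}$ a
\emph{$\beta$-ensemble} and $\rho=\E X$ its \emph{one-point measure}.
The values $\beta=1,2,4$ give the eigenvalues of the matrix models with
orthogonal, unitary and symplectic symmetry.

The universality conjecture of Wigner, Dyson and Mehta asserts that, in
the bulk of the spectrum and on the scale of the mean spacing, $X$
converges to a process that depends only on $\beta$. This is the $\Sine$
process~\cite{KS09,VV09,Nak14}. For $\mu(dx)=e^{-NV(x)}dx$, under
regularity assumptions on $V$ and on its equilibrium measure, the
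conjecture was proved for $\beta=2$ in~\cite{PS97,DKMVZ99,LL08}, for
$\beta=1,4$ in~\cite{DG07}, and for all $\beta$
in~\cite{BEY14,Shc14,BFG15}.

Some assumption is needed. Brightmore, Mezzadri and Mo~\cite{BMM15}
studied the partition function $E_N(z,t)$ of the unitary ensemble with
weight
\begin{equation}
\label{eq:bmm}
\exp\left(-\frac{z^2}{2x^2}+\frac tx-\frac{x^2}{2}\right)dx,
\end{equation}
which goes back to Berry and Shukla~\cite{BS08}. When $z$ and $t$ are of
order $N^{-1/2}$ the equilibrium measure is still the semicircle law,
yet the behaviour at the origin changes and is described by the
Painlev\'e III equation. Poles of higher order lead to further
limits~\cite{ACM16}. A general weight may have such singularities at
every scale and at unboundedly many points, and it need not have a
density at all. One would like to know exactly when the $\Sine$ limit
survives.

Our main result answers this question for all $\beta$ and all weights:
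\emph{the limit is $\Sine$ if and only if the one-point measure becomes
flat on the scale of the mean spacing.} Nothing is assumed about the
weight, or about the ensemble away from the point under observation.
Hence every departure from bulk universality is already visible in the
mean density.

The closest earlier criteria concern $\beta=2$, where the correlations
are given by the Christoffel--Darboux kernel. Lubinsky~\cite{Lub08}
reduced the sine kernel limit to a limit along the diagonal, for a fixed
measure whose density is positive and continuous at the point in
question; see also~\cite{ALS10}. Eichinger, Luki\'c and
Woracek~\cite{ELW24} found necessary and sufficient conditions, in terms
of tangent measures, when $\mu$ does not depend on $N$. For general
$\beta$ there is no kernel. There are, however, characterizations of
$\Sine$ as the minimizer of a free energy~\cite{EHL21}, as a solution of
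loop equations~\cite{BH26}, and as the solution of the
Dobrushin--Lanford--Ruelle (DLR) equations~\cite{DHLM21,Ass26,CL26}. All
of them presuppose that the weight has disappeared in the limit, and we
have to prove that it does. We know of no earlier necessary and
sufficient condition for bulk universality with general weights when
$\beta\neq2$.

It is classical that the one-point measure of a finite system determines
its external potential~\cite{CCL84}. That statement uses the exact
one-point measure on the whole line and gives no control as $N\to\infty$.
Our second result is a local and uniform version of it for $\beta=2$. It
holds whatever the shape of the density, so it applies at edges and at
singular points like the one in~\eqref{eq:bmm} as well as in the bulk.

\subsection{Two Replicas and Displacements at Fixed Density}

The usual a priori estimates rest on the regularity of the potential and
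are not available here. In Sec.~\ref{se:fluct} we replace them by a
sub-Gaussian bound for linear statistics that holds for every weight and
at every scale. We take two independent copies of the ensemble and record
which copy each particle belongs to. These labels form a ferromagnetic
Ising model, as in Sheffield's cluster swapping~\cite{She05}. The
logarithmic interaction is convex enough for the model to stay
ferromagnetic after a mean-field term is removed, and the bound then
follows from the first Griffiths inequality~\cite{Gri67}.

In Sec.~\ref{se:gibbs} we show that a limit with flat density satisfies
DLR equations with an unknown, possibly rough, weight $w$. This weight is
eliminated in Sec.~\ref{se:trans}. We displace the particles to the left
and to the right, as Fr\"ohlich and Pfister~\cite{FP81} did in their
version of the Mermin--Wagner theorem. That method was applied to
logarithmic interactions with a constant weight in~\cite{Leb24,CL26}.
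Our observation is that, when the density is flat, the two displacements
can be chosen so that the contributions of an \emph{arbitrary} weight
cancel exactly. It follows that the limit is stationary, and then that
$w$ is constant.

Sec.~\ref{se:uniq} identifies the limit. The uniqueness statement needed
there is close to those of~\cite{Ass26,CL26}, and we claim no novelty for
it; we give a direct proof suited to our hypotheses.
Sec.~\ref{se:harm} deals with $\beta=2$. It starts from the solution of
the Riemann--Hilbert problem of Fokas, Its and Kitaev~\cite{FIK92}, and
uses a maximum principle in place of a steepest descent analysis.

\section{Statement of Results}

Throughout, $\beta>0$ is fixed. The class~\eqref{eq:ens} is invariant
under affine changes of variable, so we absorb the choice of the point
and of the scale into the weight. Measures and configurations carry the
vague topology, and $\Sine$ is normalized to have intensity one. The
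following theorem is our main result.

\begin{theorem}
\label{thm:main}
Let $X_n$ be $\beta$-ensembles with arbitrary sizes $N_n$ and arbitrary
weights $\mu_n$, and let $\rho_n=\E X_n$. The following statements are
equivalent:
\begin{enumerate}
\item[\rm(a)] $\rho_n$ converges vaguely to the Lebesgue measure;
\item[\rm(b)] $X_n$ converges in distribution to $\Sine$;
\item[\rm(c)] for every $k\ge1$, the $k$-point correlation measure of
$X_n$ converges vaguely to that of $\Sine$.
\end{enumerate}
\end{theorem}

In particular, a strong form of the global law implies the local one.

\begin{corollary}
\label{co:global}
Let $X_N$ be $\beta$-ensembles with $N$ points and arbitrary weights.
Suppose that $\rho_N/N$ converges in total variation to $\sigma(x)dx$.
For $\sigma(y)>0$ set $X_{N,y}=\sum_j\delta_{N\sigma(y)(x_j-y)}$. Then,
for every bounded continuous function $F$ of the configuration,
\[
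\lim_{N\to\infty}\int\bigl|\E F(X_{N,y})-\E F(\Sine)\bigr|\,\sigma(y)\,dy=0.
\]
\end{corollary}

\begin{remark}
Weak convergence of $\rho_N/N$ is not enough. On the circle take the
weight $g(N\theta)d\theta$, where $g$ is $2\pi$-periodic and vanishes on
an interval, and map it to the line by stereographic projection. The
angles equidistribute by symmetry, but every local limit has
deterministic gaps.
\end{remark}

The double scaling limit of~\cite{BMM15} is universal under the same
hypothesis. Fix a smooth even function $\eta:\R\to[0,1]$ that equals $1$
on $[-1,1]$ and $0$ outside $[-2,2]$, and write $\eta_R(x)=\eta(x/R)$
and $X(\varphi)=\int\varphi\,dX$.

\begin{corollary}
\label{co:sing}
Assume {\rm(a)}. For $u_1\in\R$ and $u_2>0$ let
\[
\varphi(x)=\frac{u_1}{\pi x}-\frac{u_2}{2\pi^2x^2},\qquad
A_n=\int_{|x|>1}\varphi\,d\rho_n+\frac{u_2}{\pi^2},
\]
with $\varphi(0)=-\infty$. Then
\begin{equation}
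\label{eq:sing}
\lim_{n\to\infty}e^{-A_n}\,\E e^{X_n(\varphi)}
=\E\exp\Bigl(\lim_{R\to\infty}\Sine(\eta_R\varphi)\Bigr),
\end{equation}
where the inner limit exists in probability.
\end{corollary}

\begin{remark}
For the Gaussian Unitary Ensemble rescaled at the origin $A_n\to0$,
because the densities are even and uniformly bounded. Thus, when
$\beta=2$, the right-hand side of~\eqref{eq:sing} is the limit of
$E_N(z,t)/E_N(0,0)$ at fixed $(\sqrt Nt,Nz^2)=(u_1,u_2)$. This is the
quantity that is expressed through Painlev\'e III in~\cite{BMM15}.
\end{remark}

Now let $\beta=2$, and suppose that $\mu$ has infinite support and finite
moments. Let $\Lambda(z)=\prod_j(z-x_j)$. Define the \emph{mean counting
function} by $h(x)=\rho((0,x])$ for $x\ge0$ and $h(x)=-\rho((x,0])$ for
$x<0$. Denote by $h(z)$ its bounded harmonic extension to the upper half
plane $\C_+$, and set
\begin{equation}
\label{eq:r}
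r(z):=e^{2\pi ih(z)}\,\E\frac{\Lambda(z)}{\Lambda(\bar z)},\qquad z\in\C_+.
\end{equation}

\begin{theorem}
\label{thm:harm}
The function $r$ takes values in the open unit disc and satisfies
\begin{equation}
\label{eq:csg}
(1-|r|^2)\,\p\bar\p r+\bar r\,\p r\,\bar\p r=0 .
\end{equation}
That is, $r$ is a harmonic map into the disc with the metric
$|dr|^2/(1-|r|^2)$. If $\tilde r$ and $\tilde h$ belong to a second such
ensemble, of any size, then
\begin{equation}
\label{eq:comp}
|r(z)-\tilde r(z)|^2\le
16\int_\R\dist\bigl(h(x)-\tilde h(x),\Z\bigr)\frac{\ipart z}{|x-z|^2}\,dx .
\end{equation}
The same inequality holds with $\tilde r(z)=e^{2\pi iz}$ and
$\tilde h(x)=x$.
\end{theorem}

\begin{remark}
Eq.~\eqref{eq:csg} is the massless case of the complex sine-Gordon
equation of Pohlmeyer, Lund and Regge~\cite{Poh76,LR76}. The massive
equation is known to be related to the Ablowitz--Ladik hierarchy and to
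particular orthogonal polynomials~\cite{Vek98,Cla23}. Here the weight is
arbitrary and the independent variable is the spectral parameter.
\end{remark}

Let $g(z)=\int\log(z-x)\rho(dx)$, with the principal branch. Then
$r(z)=\mathcal R(z,\bar z)$, where
\[
\mathcal R(z,w):=e^{2\pi i\rho((0,\infty))-g(z)+g(w)}\,
\E\frac{\Lambda(z)}{\Lambda(w)},\qquad (z,w)\in\C_+\times\C_-.
\]

\begin{corollary}
\label{co:ratio}
For every compact set $K\subset\C_+\times\C_-$ there are $C,\gamma>0$,
depending only on $K$, with the following property. If $0<\epsilon<1$ and
$|h-\tilde h|\le\epsilon$ on $[-1/\epsilon,1/\epsilon]$, then
$|\mathcal R-\tilde{\mathcal R}|\le C\epsilon^\gamma$ on $K$.
\end{corollary}

\begin{remark}
For $\beta\ne2$ we obtain no rate of convergence, and we do not decide
whether a limiting density that is not flat determines the limiting
process.
\end{remark}

\section{Fluctuations for Arbitrary Weights}
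\label{se:fluct}

We write $\oX=X-\E X$ and denote by $\|\cdot\|_2$ the $L^2$ norm of a
random variable. Constants may depend on $\beta$.

\subsection{A Sub-Gaussian Bound}

For $z\in\C_+$ the relation $e^{i\theta}=(x-z)/(x-\bar z)$ identifies
$\R\cup\{\infty\}$ with the circle. We call $\theta$ the \emph{angle seen
from $z$}. If $\varphi$ is locally Lipschitz on $\R$ and has the same
limit at $\pm\infty$, its Lipschitz constant as a function of $\theta$ is
\[
[\varphi]_z:=\operatorname*{ess\,sup}_{x\in\R}\,
|\varphi'(x)|\,\frac{|x-z|^2}{2\ipart z}.
\]

\begin{proposition}
\label{pro:gauss}
There is a constant $C$, depending only on $\beta$, such that for every
$\beta$-ensemble, every $z\in\C_+$ and every such real $\varphi$,
\begin{equation}
\label{eq:gauss}
\E\exp\oX(\varphi)\le C\exp\bigl(4[\varphi]_z^2/\beta\bigr).
\end{equation}
\end{proposition}

\begin{proof}
We pass to the angles seen from $z$ and regard $\varphi$ as a
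$2\pi$-periodic function with Lipschitz constant $\lambda=[\varphi]_z$.
Since
\[
|x-x'|=|e^{i\theta}-e^{i\theta'}|\,\frac{|x-z|\,|x'-z|}{2\ipart z},
\]
the law of the ordered angles is the restriction to
$\mathcal L_0=\{0\le\theta_1<\dots<\theta_N<2\pi\}$ of a measure
\[
m(d\theta)=\prod_{j<l}s(\theta_l-\theta_j)^\beta\prod_j\hat\mu(d\theta_j),
\qquad s(t):=\sin(t/2)\,\mathbf 1_{(0,2\pi)}(t),
\]
on $\R^N$, where $\hat\mu$ is $2\pi$-periodic. The measure $m$ is carried
by the set $\{\theta_1<\dots<\theta_N<\theta_1+2\pi\}$. It is invariant
under the shift $S\theta=(\theta_2,\dots,\theta_N,\theta_1+2\pi)$, which
acts on this set with fundamental domain $\mathcal L_0$.

For a pair $(\theta,\theta')$ put $a_j=\min(\theta_j,\theta_j')$,
$b_j=\max(\theta_j,\theta_j')$ and
\[
M=\sum_j(\theta_j-\theta_j'),\qquad
D=\sum_j\bigl(\varphi(\theta_j)-\varphi(\theta_j')\bigr).
\]
Both $\{\theta\in\mathcal L_0\}$ and $\{a\in\mathcal L_0\}$ are
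fundamental domains for the diagonal action of $S$, which preserves $M$
and $D$. Replacing $\theta'$ by $S^q\theta'$ leaves $D$ unchanged and
turns $M$ into $M-2\pi q$. Hence, for $G\ge0$,
\begin{equation}
\label{eq:unfold}
\iint_{a\in\mathcal L_0}G(M,D)\,m(d\theta)m(d\theta')
=\E\sum_{q\in\Z}G(M-2\pi q,D),
\end{equation}
where on the right $\theta,\theta'\in\mathcal L_0$ are two independent
samples.

The exchanges $\theta_j\leftrightarrow\theta_j'$ preserve $a$, $b$ and
$\hat\mu^{\otimes2N}$, so we may average the integrand on the left over
them. Write $\ell_j=b_j-a_j$ and $\theta_j-\theta_j'=\sigma_j\ell_j$ with
$\sigma_j=\pm1$. Then
\[
M=\sum_j\sigma_j\ell_j,\qquad D=\sum_j\sigma_jd_j,\qquad
|d_j|=|\varphi(b_j)-\varphi(a_j)|\le\lambda\ell_j .
\]
The density $\Omega(\sigma)$ of $m\otimes m$ is a product over $j<l$ of
factors equal to
\[
A_{jl}=\bigl(s(a_l-a_j)s(b_l-b_j)\bigr)^\beta\quad\text{or}\quad
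B_{jl}=\bigl(s(b_l-a_j)s(a_l-b_j)\bigr)^\beta,
\]
according as $\sigma_j=\sigma_l$ or not. If $B_{jl}>0$, then
$t-u\in(0,2\pi)$ for all $t\in[a_l,b_l]$ and $u\in[a_j,b_j]$, and
\[
\log\frac{A_{jl}}{B_{jl}}
=\int_{a_l}^{b_l}\!\int_{a_j}^{b_j}\frac{\beta\,du\,dt}{4\sin^2((t-u)/2)}
\ge\frac{\beta\ell_j\ell_l}{4}.
\]
So in all cases
$A_{jl}e^{-\beta\ell_j\ell_l/8}\ge B_{jl}e^{\beta\ell_j\ell_l/8}$. Up to
a positive factor independent of $\sigma$, the function
$e^{-\beta M^2/16}$ equals
$\prod_{j<l}e^{-\beta\sigma_j\sigma_l\ell_j\ell_l/8}$. Therefore
$\Omega e^{-\beta M^2/16}$ is a positive multiple of
$\prod_{j<l}(\alpha_{jl}+\gamma_{jl}\sigma_j\sigma_l)$ with
$\alpha_{jl},\gamma_{jl}\ge0$, and its sum against any monomial in
$\sigma$ is nonnegative. Expanding the exponentials gives
\[
\sum_\sigma\Omega\,e^{-\beta M^2/16}e^{D}\le
\sum_\sigma\Omega\,e^{-\beta M^2/16}e^{\lambda M}.
\]
We integrate this inequality and apply~\eqref{eq:unfold} to both sides.
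With $\Theta(t)=\sum_qe^{-\beta(t-2\pi q)^2/16}$ we obtain
\[
\E\bigl[e^D\Theta(M)\bigr]\le e^{4\lambda^2/\beta}\,\E\,\Theta(M-8\lambda/\beta).
\]
Thus $\E e^D\le Ce^{4\lambda^2/\beta}$ with $C=\max\Theta/\min\Theta$.
Jensen's inequality in the second sample gives~\eqref{eq:gauss}.
\end{proof}

Applying~\eqref{eq:gauss} to $\pm\varphi/[\varphi]_z$, and separating real
and imaginary parts, we get
\begin{equation}
\label{eq:var}
\|\oX(\varphi)\|_2\le C[\varphi]_z
\end{equation}
for complex $\varphi$ too.

\subsection{Flat Limits}

We say that $X$ is a \emph{flat limit} if it is the limit in distribution
of $\beta$-ensembles $X_n$ that satisfy condition (a) of
Theorem~\ref{thm:main}. For such a sequence and a bounded interval $J$,
Eq.~\eqref{eq:gauss} applied to a Lipschitz majorant of $\mathbf 1_J$
gives
\begin{equation}
\label{eq:expmom}
\sup_n\E e^{tX_n(J)}<\infty\qquad\text{for all }t>0.
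\end{equation}
Hence $\E X$ is the Lebesgue measure. By Fatou's lemma, $X$
satisfies~\eqref{eq:gauss} and~\eqref{eq:var} for compactly supported
$\varphi$. In particular, each moment of the number of points of $X$ in a
unit interval is bounded independently of the interval.

Let $\mathcal F$ be the space of functions with $\varphi(\pm\infty)=0$ and
$[\varphi]_i<\infty$.

\begin{lemma}
\label{le:flat}
Let $X=\lim X_n$ be a flat limit.
\begin{enumerate}
\item[\rm(i)] For $\varphi\in\mathcal F$ there is a random variable
$\oX(\varphi)$ such that
\[
\|\oX(\varphi)-\oX(\eta_R\varphi)\|_2\le C[\varphi]_i/R,\qquad R\ge1.
\]
It satisfies~\eqref{eq:var}, and the limit does not change if the cutoffs
are translated by a fixed amount. Any finite family of variables
$\oX_n(\varphi)$ converges in distribution to the family $\oX(\varphi)$,
jointly with $X_n\to X$.
\item[\rm(ii)] For an interval $J$ of length $\ell$ we have
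$\|\oX(J)\|_2\le C\log(2+\ell)$. If $\ell\le1$, then
$\|\oX(J)\|_2\le C\ell^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|\varphi'(x)|\le2[\varphi]_i/x^2$ and
$|\varphi(x)|\le2[\varphi]_i/|x|$. For $R\le R'\le\infty$ the function
$(\eta_{R'}-\eta_R)\varphi$ vanishes on $[-R,R]$ and its derivative is at
most $C[\varphi]_i/x^2$. Therefore
$[(\eta_{R'}-\eta_R)\varphi]_{iR}\le C[\varphi]_i/R$. By~\eqref{eq:var},
$\oX(\eta_R\varphi)$ is Cauchy in $L^2$, and
$\|\oX_n((1-\eta_R)\varphi)\|_2\le C[\varphi]_i/R$ uniformly in $n$. This
gives the joint convergence, and~\eqref{eq:var} passes to the limit. The
same estimate applies to the difference between $\eta_R$ and a fixed
translate of it.

(ii) Let $\varphi_j(x)=(1-2^{-j}\dist(x,J))_+$, and let $q\ge0$ be the
least integer with $2^q\ge\ell$. Each difference
$\varphi_{j+1}-\varphi_j$ is a sum of two functions, each with Lipschitz
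constant at most $2^{-j}$ and support of length $2^{j+1}$. For each of
these, and for $\varphi_q$, the right-hand side of~\eqref{eq:var} is
bounded for a suitable $z$. The function $\varphi_0-\mathbf 1_J$ is bounded
by the indicator of two unit intervals. Summing gives the first bound. For
$\ell\le1$ use $\E X(J)^2\le(\E X(J))^{1/2}(\E X(J)^3)^{1/2}$.
\end{proof}

\section{Conditional Laws of a Flat Limit}
\label{se:gibbs}

Let $X=\lim X_n$ be a flat limit. Fix $L\ge1$ and put $I=(-L,L)$ and
$k=X(I)$. Almost surely $X$ has no point at $\pm L$.

\subsection{The Exterior Potential}

For $R\ge2L$ and $x\in\bar I$ define
\[
V_R(x):=\int_{I^c}\eta_R(y)\log|1-x/y|\,X(dy).
\]
The functions $\varphi_j(y)=(1-\eta_{2L}(y))(L/y)^j$ satisfy
$[\varphi_j]_i\le C_Lj2^{-j}$ and
\[
(1-\eta_{2L}(y))\log|1-x/y|=-\sum_{j\ge1}\frac{(x/L)^j}{j}\,\varphi_j(y).
\]
By Lemma~\ref{le:flat}(i), the series
$\Phi(x):=-\sum_jj^{-1}(x/L)^j\,\oX(\varphi_j)$ is almost surely analytic
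near $\bar I$, and its $C^1(\bar I)$ norm is in $L^2$. Since $\eta$ is
even, the limit
\[
v(x):=\lim_{R\to\infty}\int(\eta_R-\eta_{2L})(y)\log|1-x/y|\,dy
\]
exists and is analytic near $\bar I$. The same lemma gives
\begin{equation}
\label{eq:V}
\lim_{R\to\infty}\E\|V-V_R\|^2_{C^1(\bar I)}=0,
\qquad V:=V_{2L}+\Phi+v.
\end{equation}
Thus $V$ is a smooth function on $\bar I$ determined by $X|_{I^c}$. Every
term of $V_R$ is concave, and $X|_{I^c}\ne0$ by Lemma~\ref{le:flat}(ii).
Hence $V''<0$.

\subsection{Existence of a Limiting Weight}

\begin{proposition}
\label{pro:gibbs}
There is a deterministic positive function $w\in L^1(I)$, with
$\log w\in L^1(I)$, that has the following property. Given $X|_{I^c}$ and
$k$, the points of $X$ in $I$, listed in random order, have the density
\begin{equation}
\label{eq:gibbs}
p(x_1,\dots,x_k)=\frac1{Z_I}\prod_{j<l}|x_l-x_j|^\beta
\prod_{j=1}^kw(x_j)e^{\beta V(x_j)}.
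\end{equation}
\end{proposition}

\begin{proof}
Define $V_{2L,n}$ and $\Phi_n$ as above, with $X_n$ and
$\oX_n=X_n-\rho_n$ in place of $X$ and $\oX$. Put
$\Pi_n=\exp(\beta V_{2L,n}+\beta\Phi_n)\in C(\bar I)$. By
Lemma~\ref{le:flat}(i) and the bound on $[\varphi_j]_i$, the pair
$(X_n,\Pi_n)$ converges in distribution to $(X,\Pi)$, where
$\Pi=e^{\beta(V-v)}>0$. For large $n$ let $\nu_n$ be the probability
measure on $I$ proportional to
\[
\exp\left(\beta\int(1-\eta_{2L}(y))\log|1-x/y|\,\rho_n(dy)\right)\mu_n(dx).
\]
By~\eqref{eq:ens}, the conditional law of the $k_n$ points of $X_n$ in $I$
is proportional to
\begin{equation}
\label{eq:gibbsn}
\prod_{j<l}|x_l-x_j|^\beta\prod_j\Pi_n(x_j)\,\nu_n(dx_j).
\end{equation}
Along a subsequence, $\nu_n$ converges weakly to a probability measure
$\nu$ on $\bar I$.

\emph{Step 1: $\nu$ has full support.} Otherwise there is a nonempty open
interval $J\subset I$ with $\nu_n(J)\to0$. Take $a$ in the support of
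$\nu$ and let $A=I\cap(a-\delta,a+\delta)$, so that
$\liminf\nu_n(A)>0$. Let $\mathcal A_n$ be the event that
\[
X_n(J)\ge1,\quad X_n([a-2\delta,a+2\delta])=0,\quad k_n\le K,\quad
K^{-1}\le\Pi_n\le K .
\]
Because $\E X$ is the Lebesgue measure, $\liminf\PP(\mathcal A_n)>0$ if
$\delta$ is small and $K$ is large. Now condition on the exterior
configuration and on $x_2,\dots,x_{k_n}$, with values compatible with
$\mathcal A_n$. These points are at distance at least $\delta$ from $A$.
So, by~\eqref{eq:gibbsn}, the conditional probability that $x_1\in J$ is
at most $C\nu_n(J)/\nu_n(A)$, where $C$ depends on $\delta$, $K$ and $L$.
By symmetry $\PP(\mathcal A_n)\le KC\nu_n(J)/\nu_n(A)\to0$, which is a
contradiction.

\emph{Step 2: passage to the limit.} The normalized
measure~\eqref{eq:gibbsn} depends continuously on $(k_n,\Pi_n,\nu_n)$
wherever the normalizing constant is positive. By Step~1 this is almost
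surely so at $(k,\Pi,\nu)$. Testing against bounded continuous functions
of the interior and of the exterior configurations, we find that the
conditional law of $X|_I$ given $(X|_{I^c},k)$ is~\eqref{eq:gibbsn} with
$(k,\Pi,\nu)$. Consequently the intensity of $X$ on $\bar I$ is
$u(x)\nu(dx)$ with $0<u\le\infty$. As it is also the Lebesgue measure, the
two measures $\nu$ and $dx$ are equivalent. This proves~\eqref{eq:gibbs}
with $w=e^{-\beta v}d\nu/dx$.

\emph{Step 3: $\log w$ is integrable.} We have
\[
\sum_j\log w(x_j)=\log p+\log Z_I-\beta\sum_{j<l}\log|x_l-x_j|
-\beta\sum_jV(x_j).
\]
The conditional expectation of $(\log p)_-$ is at most $1+k\log2L$,
because $t\log t\ge-1$. Choose $c>0$ so that $\{w\ge c\}$ has positive
measure. Jensen's inequality on $\{w\ge c\}^k$ gives
$\log Z_I\ge-Ck^2-Ck\|V\|_{L^1(I)}$. The last two terms are bounded below
by $-Ck^2-\beta k\sup V_+$. Both $\|V\|_{L^1(I)}$ and $\sup V_+$ are at
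most $C(1+X([-4L,4L])+\sup|\Phi|)$, which is in $L^2$. Thus the negative
part of $\sum_j\log w(x_j)$ is integrable. Since
$\E\sum_j(\log w)_+(x_j)\le\int_Iw<\infty$, it follows that
$\int_I(\log w)_-=\E\sum_j(\log w)_-(x_j)<\infty$.
\end{proof}

\section{Elimination of the Weight}
\label{se:trans}

\subsection{The Entropy of a Displacement}

Let $\kappa$ be a smooth function on the torus $(\R\cup\{\infty\})^2$ that
vanishes when either argument is $\infty$. Denote by $|\kappa|_R$ its
$C^6$ norm in the angles seen from $iR$. We claim that the limit
\[
\mathcal C(\kappa):=\lim_{R'\to\infty}
\E\iint\kappa(x,y)\eta_{R'}(x)\eta_{R'}(y)\,\oX(dx)\oX(dy)
\]
exists, and that for every $R>0$
\begin{equation}
\label{eq:Cbound}
|\mathcal C(\kappa)|\le C|\kappa|_R .
\end{equation}
Indeed, let $e_j=e^{ij\theta}-1\in\mathcal F$, where $\theta$ is the angle
seen from $iR$. Then $[e_j]_{iR}=|j|$. Because $\kappa$ vanishes on the
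two axes, its Fourier series can be written as
\[
\kappa(x,y)=\sum_{j,l\ne0}c_{jl}e_j(x)e_l(y),\qquad
|c_{jl}|\le|\kappa|_R\,|jl|^{-3}.
\]
Lemma~\ref{le:flat}(i) now gives
$\mathcal C(\kappa)=\sum c_{jl}\,\E[\oX(e_j)\oX(e_l)]$
and~\eqref{eq:Cbound}.

Take $\psi\in C_c^\infty(\R)$ with $\sup|\psi'|<1$, and let $T$ be the
\emph{inverse} of the map $y\mapsto y+\psi(y)$. Define
\[
\kappa_\psi(x,y):=\log\frac{T(x)-T(y)}{x-y},
\]
\[
\mathcal E(\psi):=-\iint\log|x-y|\,\psi'(x)\psi'(y)\,dx\,dy
=\frac12\int|t|\,|\hat\psi(t)|^2dt,
\]
where $\hat\psi(t)=\int\psi(x)e^{-itx}dx$. The kernel $\kappa_\psi$ is of
the type considered above, and $\kappa_\psi(x,x)=\log T'(x)$. Let
$\mathcal H(\psi)\ge0$ be the relative entropy of the law of
$TX=\sum_{x\in X}\delta_{T(x)}$ with respect to that of $X$.

\begin{lemma}
\label{le:entropy}
If $\psi$ is supported in $I$ and $w$ is given by
Proposition~{\rm\ref{pro:gibbs}}, then
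\begin{equation}
\label{eq:entropy}
\mathcal H(\psi)=-\int\psi'\log w
+\Bigl(1-\frac\beta2\Bigr)\int(1+\psi')\log(1+\psi')
+\frac\beta2\mathcal E(\psi)-\frac\beta2\mathcal C(\kappa_\psi).
\end{equation}
\end{lemma}

\begin{proof}
The map $T$ changes neither $X|_{I^c}$ nor $k$. Hence
\[
-\mathcal H(\psi)=\E\log
\frac{p(T(x_1),\dots,T(x_k))\prod_jT'(x_j)}{p(x_1,\dots,x_k)}.
\]
By~\eqref{eq:V} and~\eqref{eq:gibbs}, the logarithm is the limit in $L^1$,
as $R\to\infty$, of
\[
\sum_j\log\frac{w(T(x_j))}{w(x_j)}
+\Bigl(1-\frac\beta2\Bigr)\sum_j\log T'(x_j)
+\frac\beta2\iint\kappa_\psi(x,y)\eta_R(x)\eta_R(y)X(dx)X(dy).
\]
The double integral includes the diagonal, which accounts for the term
$-\beta/2$ in front of the second sum.

The image of the Lebesgue measure under $T$ is $(1+\psi')dy$. So the two
sums have expectations $\int\psi'\log w$ and
$-\int(1+\psi')\log(1+\psi')$. The expectation of the double integral is
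the sum of a covariance term, which tends to $\mathcal C(\kappa_\psi)$,
and of
\[
\iint\log|x-y|\,\bigl[(\eta_R+\psi')(x)(\eta_R+\psi')(y)-\eta_R(x)\eta_R(y)\bigr]dx\,dy
=-\mathcal E(\psi)-2\int\psi\,U_R',
\]
where $U_R(x)=\int\log|x-y|\,\eta_R(y)dy$. Finally,
$U_R'(x)=U_1'(x/R)\to U_1'(0)=0$ locally uniformly, since $\eta$ is even.
\end{proof}

The unknown weight enters~\eqref{eq:entropy} only through a term that is
\emph{exactly linear} in $\psi$. This is a consequence of the flatness of
the density, and the next proof depends on it.

\subsection{Translation Invariance}

\begin{proposition}
\label{pro:stat}
Every flat limit is stationary, and for every $L$ the function $w$
in~\eqref{eq:gibbs} is constant.
\end{proposition}

\begin{proof}
For $\chi\in C_c^\infty(\R)$ put
$\mathcal D\chi(x,y)=(\chi(x)-\chi(y))/(x-y)$. The kernel
$\kappa_{\epsilon\chi}$ is jointly smooth in $\epsilon$, near $0$, and in
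the point of the torus. Therefore
\begin{equation}
\label{eq:taylor}
|\kappa_{\epsilon\chi}+\epsilon\mathcal D\chi|_1=O(\epsilon^2),
\qquad\epsilon\to0.
\end{equation}

Fix $\tau\in\R$, suppose that $\chi=1$ near the origin, and take
$\psi(x)=\tau\chi(x/R)$ with $R$ large. By scaling,
$|\kappa_{\pm\psi}|_R=|\kappa_{\pm\tau\chi/R}|_1=O(1/R)$ and
$\mathcal E(\psi)=\tau^2\mathcal E(\chi)$. The second term
of~\eqref{eq:entropy} is $O(\int\psi'^2)=O(1/R)$. When we
add~\eqref{eq:entropy} for $\psi$ and $-\psi$ the weight cancels,
and~\eqref{eq:Cbound} leaves
\[
\mathcal H(\psi)+\mathcal H(-\psi)=\beta\tau^2\mathcal E(\chi)+O(1/R).
\]
On a fixed bounded interval, and for large $R$, the process $TX$ coincides
with the translate of $X$ by $-\tau$. By Pinsker's inequality, the total
variation distance between the laws of $X$ and of this translate on any
bounded interval is at most $(\beta\tau^2\mathcal E(\chi)/2)^{1/2}$.

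Now take $\chi=q^{-1}\sum_{j=1}^q\eta_{R_j}$. The cross terms in
$\mathcal E(\chi)$ tend to zero as $R_{j+1}/R_j\to\infty$, so
$\mathcal E(\chi)\to\mathcal E(\eta)/q$. This is arbitrarily small, and
hence $X$ is stationary.

Next, let $\psi\in C_c^\infty(I)$ be arbitrary. By~\eqref{eq:entropy}
and~\eqref{eq:taylor},
\[
0\le\mathcal H(\epsilon\psi)=-\epsilon\int\psi'\log w
+\frac{\beta\epsilon}2\,\mathcal C(\mathcal D\psi)+O(\epsilon^2)
\]
for both signs of $\epsilon$. Thus
\begin{equation}
\label{eq:loop}
\int\psi'\log w=\frac\beta2\,\mathcal C(\mathcal D\psi).
\end{equation}
The functional $\psi\mapsto\mathcal C(\mathcal D\psi)$ is a distribution
on $\R$. It is translation invariant, by stationarity and
Lemma~\ref{le:flat}(i), so it equals $\alpha\int\psi$ for some constant
$\alpha$. For $\psi=\eta_R$ we have $|\mathcal D\psi|_R=O(1/R)$ and
$\int\psi\ge2R$. By~\eqref{eq:Cbound}, $\alpha=0$, and~\eqref{eq:loop}
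shows that $w$ is constant.
\end{proof}

\section{Reduction to $\Sine$}
\label{se:uniq}

\subsection{Uniqueness of the Flat Limit}

Let $X$ and $X'$ be independent flat limits and put $\xi=X-X'$. Fix
$m\ge1$ and $G\in C_c^\infty((0,\infty)^m)$. If $x_1<\dots<x_k$ are the
points of $X$ in an interval $J$, set
\[
F_J(X):=\sum_{j=1}^{k-m}G(x_{j+1}-x_j,\dots,x_{j+m}-x_{j+m-1}).
\]
In this subsection the constants may depend on $G$.

\begin{lemma}
\label{le:gaps}
If $J$ has length $\ell$ and $\ell$ is large, then
\[
\E\bigl[\,|F_J(X)-F_J(X')|\,\mathbf 1_{\xi(J)=0}\bigr]\le C\sqrt\ell\,\log^3\ell .
\]
\end{lemma}

\begin{proof}
By stationarity we may take $J=I=(-L,L)$. Condition on the two exterior
configurations and on the two numbers of interior points, and suppose that
both numbers equal $k$. Let $Q$ and $Q'$ be the conditional laws of the
ordered interior points. By Proposition~\ref{pro:stat}, $Q$ has a density
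proportional to $e^{-U}$ on the convex set $\{-L<x_1<\dots<x_k<L\}$, where
\[
U(x)=-\beta\sum_{j<l}\log(x_l-x_j)-\beta\sum_jV(x_j).
\]
Since $V''<0$, the Hessian of $U$ is positive definite. Let $G$ be
supported in $(0,K)^m$, and let $q_x(y)$ be the sum of $(y_{j+1}-y_j)^2$
over those $j$ for which $x_{j+1}-x_j\le K$. Regarding $F=F_I$ as a
function of $x$, we have
\[
\Hess U\ge\beta K^{-2}q_x,\qquad \pm\Hess F\le Cq_x,\qquad
(\nabla F\cdot y)^2\le Ck\,q_x(y).
\]
So $\Hess(U-tF)\ge\frac12\Hess U$ for $|t|\le t_0$, where $t_0>0$ depends
only on $\beta$ and $G$.

The Brascamp--Lieb inequality~\cite{BL76} states that
$\Var F\le\E\langle\nabla F,(\Hess U_1)^{-1}\nabla F\rangle$ under a
density proportional to $e^{-U_1}$ on a convex set, provided that
$\Hess U_1>0$. Taking $U_1=U-tF$, we see that the variance of $F$ under
each of these tilted measures is at most $Ck$. Hence
\[
\Var_QF\le Ck,\qquad \log\E_Qe^{t(F-\E_QF)}\le Ckt^2\quad(|t|\le t_0),
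\]
and the same holds for $Q'$. The variational inequality for the relative
entropy $H(Q'|Q)$ gives
\begin{equation}
\label{eq:means}
|\E_{Q'}F-\E_QF|\le t^{-1}H(Q'|Q)+Ckt,\qquad0<t\le t_0.
\end{equation}

Let $W$ be the exterior potential of $X$ minus that of $X'$. Then
\[
H(Q'|Q)+H(Q|Q')=\beta(\E_Q-\E_{Q'})\sum_jW(x_j).
\]
For $x\in I$ let $J_x$ be the interval between $x$ and the nearest
endpoint of $I$, and let $d$ be its length. When $\xi(I)=0$ we have
$|\xi((-L,x])|=|\xi(J_x)|$ for almost every $x$. Integration by parts
therefore yields
\[
\E\bigl[H(Q'|Q)\mathbf 1_{\xi(I)=0}\bigr]
\le\beta\,\E\Bigl[\mathbf 1_{\xi(I)=0}\int_IW\,d\xi\Bigr]
\le\beta\int_I\|W'(x)\|_2\,\|\xi(J_x)\|_2\,dx .
\]
By~\eqref{eq:V}, $W'(x)$ is the limit in $L^2$ of
$\int_{I^c}\eta_R(y)(x-y)^{-1}\xi(dy)$. We integrate by parts outwards
from $\pm L$ and use Lemma~\ref{le:flat}(ii). The derivative of the cutoff
contributes $O(R^{-1}\log R)$, and so
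\[
\|W'(x)\|_2\le C\int_0^\infty\frac{\log(2+s)}{(s+d)^2}\,ds
\le C\,\frac{\log(2+d)}{d}.
\]
Using Lemma~\ref{le:flat}(ii) once more,
\[
\E\bigl[H(Q'|Q)\mathbf 1_{\xi(I)=0}\bigr]
\le C\int_0^1s^{-3/4}ds+C\int_1^L\frac{\log^2(2+s)}s\,ds\le C\log^3\ell .
\]
The lemma follows from~\eqref{eq:means} with $t=\ell^{-1/2}$, from the
variance bounds, and from $\E k=\ell$.
\end{proof}

\begin{proposition}
\label{pro:uniq}
Any two flat limits have the same law.
\end{proposition}

\begin{proof}
Both processes are stationary and simple and have intensity one. By
Lemma~\ref{le:flat}(ii) they are almost surely nonempty. Such a process is
determined by its Palm measure, and hence by the Palm laws of its first
$m$ gaps, $m\ge1$~\cite[Chap.~13]{DVJ08}. By the ergodic theorem,
$F_{(0,\ell]}(X)/\ell$ converges almost surely, and the mean of the limit
is the Palm expectation of $G$. If the laws of $X$ and $X'$ differ, there
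are therefore $m$, $G$ and $\epsilon,\ell_0>0$ for which the event
\[
\mathcal B=\bigl\{|F_{(0,\ell]}(X)-F_{(0,\ell]}(X')|\ge\epsilon\ell
\ \text{ for all }\ell\ge\ell_0\bigr\}
\]
has probability $b>0$.

For large $R$ let $\mathcal S$ be the set of $s\in[0,R]$ such that
$|\xi((0,s])|\le K\log R$ and the pair $(X,X')$, translated by $-s$,
belongs to $\mathcal B$. By Lemma~\ref{le:flat}(ii),
$\E|\mathcal S|\ge bR/2$ if the constant $K$ is large enough. The function
$s\mapsto\xi((0,s])$ takes at most $2K\log R+1$ values on $\mathcal S$. By
the Cauchy--Schwarz inequality, the set of pairs $s<t$ in $\mathcal S$
with $\xi((s,t])=0$ has expected area at least $cR^2/\log R$. By
stationarity, this expected area is at most
\[
R\int_0^R\PP\bigl(\mathcal B,\ \xi((0,\ell])=0\bigr)\,d\ell .
\]
The range $\ell\le\sqrt R$ contributes at most $R^{3/2}$. So there are
arbitrarily large $\ell$ with
$\PP(\mathcal B,\ \xi((0,\ell])=0)\ge c'/\log\ell$. For these $\ell$,
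Lemma~\ref{le:gaps} gives
$c'\epsilon\ell/\log\ell\le C\sqrt\ell\log^3\ell$, which is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and of its Corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta_j\in(-\pi,\pi)$ be the angles of the circular $\beta$-ensemble
of size $N$. The points $N\theta_j/2\pi$ converge in distribution to
$\Sine$~\cite{KS09,Nak14}, and hence so do the points
$(N/\pi)\tan(\theta_j/2)$. The latter form an ensemble~\eqref{eq:ens} with
weight $(1+\pi^2x^2/N^2)^{-1-\beta(N-1)/2}dx$ and one-point measure
$(1+\pi^2x^2/N^2)^{-1}dx$. Thus $\Sine$ is a flat limit.

Under (a) the sequence $X_n$ is tight and all its limit points are flat
limits. Proposition~\ref{pro:uniq} gives (b), and then (c) follows
from~\eqref{eq:expmom}. Statement (a) is the case $k=1$ of (c).

Finally, assume (b) and let $\varphi$ be Lipschitz with compact support.
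The variables $X_n(\varphi)$ are tight, and $X_n(\varphi)-\rho_n(\varphi)$
is bounded in $L^2$ by~\eqref{eq:var}. So $\rho_n(\varphi)$ is bounded,
the $X_n(\varphi)$ are uniformly integrable, and
$\rho_n(\varphi)\to\int\varphi$. This is (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:global}]
Fix $R,K>0$. Let $\Delta_N(y)$ be the total variation on $[-R,R]$ of the
difference between $\E X_{N,y}$ and the Lebesgue measure. If
$\sigma(y)\ge1/K$, then
\[
\Delta_N(y)\le N\int_{|x-y|\le RK/N}\bigl|N^{-1}\rho_N(dx)-\sigma(y)dx\bigr|.
\]
By Fubini's theorem,
\[
\int_{\sigma\ge1/K}\Delta_N(y)\,dy\le2RK\Bigl(\|N^{-1}\rho_N-\sigma\,dx\|
+\sup_{|s|\le RK/N}\|\sigma(\cdot+s)-\sigma\|_{L^1}\Bigr)\to0 .
\]
Every subsequence thus has a further subsequence along which $X_{N,y}$
satisfies (a) for almost every $y$ with $\sigma(y)>0$.
Theorem~\ref{thm:main} and dominated convergence complete the proof.
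\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:sing}]
Let $\varphi_1=(1-\eta)\varphi\in\mathcal F$. Then
\[
X_n(\varphi)-A_n=X_n(\eta\varphi)+\oX_n(\varphi_1)
-\int_{|x|>1}\eta\varphi\,d\rho_n-\frac{u_2}{\pi^2}.
\]
The sum of the last two terms tends to $\lim_R\int\eta_R\varphi_1\,dx$. By
Theorem~\ref{thm:main} and Lemma~\ref{le:flat}(i), the exponential of the
right-hand side converges in distribution to the random variable
in~\eqref{eq:sing}. Since $\eta\varphi$ is bounded above, these
exponentials are bounded in $L^2$ by~\eqref{eq:gauss}
and~\eqref{eq:expmom}. Hence their expectations converge.
\end{proof}

\section{Unitary Ensembles and Harmonic Maps}
\label{se:harm}

In this section $\beta=2$. We prove Theorem~\ref{thm:harm} and
Corollary~\ref{co:ratio}.

\subsection{The Differential Equation}

Let $\pi_j$ be the monic orthogonal polynomials of $\mu$, and define the
column vectors
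\[
\mathbf p(z)=\begin{pmatrix}\pi_N(z)\\
\pi_{N-1}(z)\big/\int\pi_{N-1}^2d\mu\end{pmatrix},\qquad
\mathbf q(z)=\int\frac{\mathbf p(x)}{z-x}\,\mu(dx).
\]
Up to conjugation by a constant diagonal matrix, $(\mathbf p,\mathbf q)$
is the solution of the Riemann--Hilbert problem of~\cite{FIK92}. We use
the known formula~\cite{BDS03}
\begin{equation}
\label{eq:bds}
\E\frac{\Lambda(z)}{\Lambda(w)}=\det\bigl(\mathbf p(z),\mathbf q(w)\bigr),
\qquad w\notin\R .
\end{equation}
Its value and its $z$-derivative at $w=z$ give
$\det(\mathbf p,\mathbf q)=1$ and $\det(\mathbf p',\mathbf q)=g'$.

In $\C_+$ set $\mathbf a=e^{-g}\mathbf p$ and $\mathbf b=e^{g}\mathbf q$.
Then $\det(\mathbf a,\mathbf b)=1$ and $\det(\mathbf a',\mathbf b)=0$, so
that $\det(\mathbf a,\mathbf b')=0$ as well. Consequently
\[
\mathbf a'=\alpha\,\mathbf b,\qquad \mathbf b'=\lambda\,\mathbf a
\]
for two holomorphic functions $\alpha$ and $\lambda$. Since
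$\ipart g(z)=\pi\rho((0,\infty))-\pi h(z)$, Eqs.~\eqref{eq:r}
and~\eqref{eq:bds} show that $r=\det(\mathbf a,\bar{\mathbf b})$ up to a
constant factor of modulus one. This factor does not
affect~\eqref{eq:csg}, and we drop it. Then
\[
\p r=\alpha\det(\mathbf b,\bar{\mathbf b}),\qquad
\bar\p r=\bar\lambda\det(\mathbf a,\bar{\mathbf a}),\qquad
\p\bar\p r=\alpha\bar\lambda\det(\mathbf b,\bar{\mathbf a})
=-\alpha\bar\lambda\,\bar r .
\]
The Pl\"ucker relation for the four vectors
$\mathbf a,\mathbf b,\bar{\mathbf a},\bar{\mathbf b}$ reads
\[
\det(\mathbf a,\bar{\mathbf a})\det(\mathbf b,\bar{\mathbf b})=1-|r|^2 .
\]
Hence $\p r\,\bar\p r=\alpha\bar\lambda(1-|r|^2)$, and~\eqref{eq:csg}
follows. The random variable $\Lambda(z)/\Lambda(\bar z)$ has modulus one.
It is not constant, because the support of $\mu$ is infinite. Therefore
$|r|<1$.

\subsection{The Maximum Principle}

In the coordinates $r=e^{i\phi}\sin\vartheta$ the metric of the disc is
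\[
\frac{|dr|^2}{1-|r|^2}=d\vartheta^2+\tan^2\vartheta\,d\phi^2,
\qquad0\le\vartheta<\pi/2 .
\]
It is negatively curved but not complete. For $\vartheta_0<\pi/2$, extend
$\tan\vartheta$ from $[0,\vartheta_0]$ to a smooth convex function on
$[0,\infty)$. This embeds the ball $\{\vartheta\le\vartheta_0\}$ in a
complete, simply connected surface of nonpositive curvature. Balls in such
a surface are convex. So the distance $\mathrm d$ between two points of
the ball does not depend on the extension or on $\vartheta_0$, and it is
the Riemannian distance of the disc. Clearly
\[
|r_1-r_2|\le\mathrm d(r_1,r_2)\le\pi .
\]

The squared distance between two harmonic maps into a complete, simply
connected manifold of nonpositive curvature is subharmonic~\cite{SY79}.
Applying this on compact subsets of $\C_+$, we see that
$u=\mathrm d(r,\tilde r)^2$ is a bounded subharmonic function. This covers
$\tilde r(z)=e^{2\pi iz}$, which solves~\eqref{eq:csg} because it is
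holomorphic.

If $x\in\R$ is not an atom of $\rho$, dominated convergence
in~\eqref{eq:r} gives $r(x+iy)\to e^{2\pi ih(x)}$ as $y\downarrow0$. The
same holds for $\tilde r$. The angle between the two limits is
$\delta=2\pi\dist(h(x)-\tilde h(x),\Z)\le\pi$. Join them by two radial
segments and an arc of the circle $\vartheta=\pi/2-\epsilon$. This path has
length at most $2\epsilon+\delta/\epsilon$. Taking
$\epsilon=\sqrt{\delta/2}$, or $\epsilon\to0$ if $\delta=0$, we obtain
\[
\limsup_{y\downarrow0}u(x+iy)\le8\delta
=16\pi\dist\bigl(h(x)-\tilde h(x),\Z\bigr)
\]
for all but countably many $x$. The function $u(\cdot+iy)$ is bounded
above by the Poisson integral of its values on $\R$. Letting
$y\downarrow0$ and using Fatou's lemma gives~\eqref{eq:comp}. This
completes the proof of Theorem~\ref{thm:harm}.

\begin{proof}[Proof of Corollary~\ref{co:ratio}]
The function $\mathcal R-\tilde{\mathcal R}$ is holomorphic in
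$\C_+\times\C_-$. Proposition~\ref{pro:gauss}, with
$\varphi(x)=\log|(z-x)/(w-x)|$, bounds it on each compact set by a
constant that does not depend on the ensembles. Write $z=s+it$ and
$w=s-it$. By~\eqref{eq:comp}, it is $O(\sqrt\epsilon)$ for real $(s,t)$ in
a fixed neighbourhood of $(0,1)$. The two-constants theorem, applied first
in $s$ and then in $t$, gives a bound $C\epsilon^{\gamma_0}$, with
$\gamma_0>0$, in a complex neighbourhood of $(z,w)=(i,-i)$. The three
circles theorem, applied in $z$ and in $w$ after mapping each half plane
onto a disc, extends this bound to $K$ with a smaller exponent.
\end{proof}

\end{document}
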